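# RANKING on Random Bipartitions for Oblivious Matching in General Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the oblivious matching problem in general graphs, in which an algorithm must probe pairs of vertices without knowing which are edges and must keep every edge that it finds. We obtain an approximation ratio of 0.55 for arbitrary edge weights, improving on the 0.5014 of Tang, Wu, and Zhang [TWZ23]. For unit weights we obtain $4/7>0.571$, improving on the 0.560 of Derakhshan and Yu [DY26]. Our algorithms repeatedly run a version of RANKING across a fresh random bipartition of the vertices. In the weighted case we follow an idea of Jin and Williamson [JW20]: we isolate the conditions that the analysis needs and express them as a linear program on a small grid. We give a feasible solution that can be checked by hand. We also show that, for our choice of parameters, this analysis cannot prove a weighted ratio of 0.554.

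## 1 Introduction

An instance of the maximum-weight matching problem is a graph $G=(V,E)$ with a weight $w_{uv}>0$ on each edge. We seek a set of vertex-disjoint edges of largest total weight. In the *oblivious* version, the algorithm knows $V$, a set of candidate pairs, and their weights, but not which candidates belong to $E$. It lists the candidates in a possibly random order, and they are probed in that order. A pair joins the matching if it is an edge and both endpoints are still unmatched. The algorithm has *approximation ratio* $\Gamma$ if, for every $E$, the expected weight of this matching is at least $\Gamma$ times the optimum. Listing the pairs by decreasing weight gives $\frac12$.

The study of the unweighted problem goes back to Dyer and Frieze [DF91] and to Aronson, Dyer, Frieze, and Suen [ADFS95], who were the first to beat $\frac12$. Chan, Chen, Wu, and Zhao [CCWZ18] prove a ratio of 0.523 for the RANKING algorithm of Karp, Vazirani, and Vazirani [KVV90], adapted to general graphs. Tang, Wu, and Zhang [TWZ23] obtain 0.531 with a different algorithm. Derakhshan, Roghani, Saneian, and Yu [DRSY26] raise the bound for RANKING to 0.546, and Derakhshan and Yu [DY26] raise it to 0.560. Goel and Tripathi [GT12] show that no algorithm achieves 0.792.

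Much less is known with weights. For bipartite graphs, Huang, Sun, Wu, and Zhao [HSWZ25] obtain 0.659, and Peng and Tang [PT26] continue this line with their Harmonic Ranking algorithm. For general graphs, the best ratios known to us are 0.5015 for vertex weights, due to Chan, Chen, and Wu [CCW18], and 0.5014 for edge weights, due to Tang et al. The difficulty comes from odd cycles. In a bipartite graph, adding a vertex never hurts its neighbors, but in a general graph it can. Tang et al. deal with this by making payments to the vertices that are hurt, building on Huang et al. [HKT+20].

We show that a ratio well above $\frac12$ is possible with edge weights, and we also improve the unweighted bound.

**Theorem 1.** *Edge-weighted oblivious matching in general graphs has a randomized algorithm with approximation ratio $11/20$.*

**Theorem 2.** *Unweighted oblivious matching in general graphs has a randomized algorithm with approximation ratio $4/7$.*

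Both algorithms run in expected polynomial time. Theorem 1 covers vertex weights by setting $w_{uv}=w_u+w_v$. It also applies to query-commit matching, in which edges exist independently with known probabilities. The best ratio we know of for that problem on weighted general graphs is 0.535, due to MacRury and Ma [MM24].

We avoid odd cycles by splitting the vertices at random into two sides and probing only pairs that cross. This is a standard device (see [FHM26] for a recent use), and by itself it loses half of the optimum. We repeat it with fresh sides until every pair has been probed, and we show that what an edge gains when it crosses outweighs what it loses when it does not. With weights there is a further danger: while a heavy edge waits to cross, a very light edge may take one of its endpoints. We control this by stopping each round at a random priority.

Our analysis builds on that of Huang, Tang, Wu, and Zhang [HTWZ19] for vertex-weighted bipartite matching with random arrivals, in which a function of the ranks of both endpoints divides the weight of an edge. Jin and Williamson [JW20] drop the closed form of that function, keep only the conditions that the proof uses, and let a linear program choose its values on a grid. We apply their idea to the two-variable functions that divide the gains and losses of a round between the endpoints of an edge.

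Section 2 recalls the facts that we need. Section 3 gives the algorithms and reduces their analysis to a single round. Section 4 derives the linear program, Section 5 reduces it to finitely many constraints, and Section 6 gives a solution, proving Theorem 1. Section 7 proves Theorem 2. We discuss the limits of the analysis in Section 8 and open questions in Section 9.

## 2 Background

We use the randomized primal-dual method of Devanur, Jain, and Kleinberg [DJK13]. When an edge is matched, its weight is divided into nonnegative *shares* for its two endpoints. Let $\alpha_u$ be the share of $u$, with $\alpha_u=0$ if $u$ is unmatched. Suppose that

$$\mathbb E[\alpha_u+\alpha_v]\ge \Gamma w_{uv}\qquad\text{for every } uv\in E. \tag{1}$$

Summing (1) over an optimal matching then shows that the ratio is at least $\Gamma$.

Given an order on the edges of a graph, the *greedy run* scans the edges and accepts each one whose endpoints are both free. The following monotonicity property is standard in analyses of RANKING [KVV90, DJK13].

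**Lemma 3.** *Let $B$ be a bipartite graph with ordered edges, and let $u$ and $v$ lie on opposite sides. If the greedy run on $B-u$ matches $v$ by an edge $e$, then the run on $B$ matches $v$ by $e$ or by an earlier edge.*

*Proof.* Say that $u$ is on the left, and perform the two runs together. We claim that at all times, each left vertex free in $B-u$ is free in $B$, and each right vertex free in $B$ is free in $B-u$. An edge could destroy either property only if its left endpoint is free in $B-u$ and its right endpoint is free in $B$. By induction, both endpoints are then free in both runs, so both runs accept it. Applying the second property to $v$ gives the lemma. ∎

We write $z^+=\max\{z,0\}$. Several times we use the following fact, which follows by differentiation: for $a,b>0$ and $z\ge0$,

$$az^3-bz^2\ge-\frac{4b^3}{27a^2}. \tag{2}$$

## 3 Relaxing Bipartiteness

Both algorithms build their list in rounds, until every candidate is listed. In each round, every vertex independently picks a *side*, left or right with equal probability, and a random *type*. An unlisted pair is *crossing* if its endpoints pick different sides. The round sorts the crossing pairs, breaking ties by a fixed order, and appends a prefix of them to the list.

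**Algorithm WEIGHTED.** A vertex has type $i\in\{1,2,3,4\}$ with probability $n_i/5$, and then has *price* $c_i$, where

$$(n_1,n_2,n_3,n_4)=(1,1,1,2),\qquad (c_1,c_2,c_3,c_4)=(9,11,14,17).$$

A pair of weight $w$ with endpoint types $i,j$ has *priority* $w/(c_i+c_j)$. Pairs are sorted by decreasing priority. Let $\bar a$ be the largest weight of an unlisted pair, divided by 18. We draw $U$ uniformly from $[0,1]$ and append the crossing pairs whose priority is at least the *cutoff* $\bar a\sqrt U$. Thus a crossing pair of priority $a$ is appended with probability $(a/\bar a)^2$. If it is matched, its endpoints get shares $c_ia$ and $c_ja$. (Priorities that depend on the ranks of both endpoints come from the bipartite algorithms of [HSWZ25, PT26], and we do not claim this harmonic form as new.)

**Algorithm UNIT.** The type of a vertex is a *rank*, uniform in $[0,1]$. All crossing pairs are appended, in increasing order of the sum of their ranks. A vertex of rank $x$ matched to a vertex of rank $y$ gets share $\frac12+\frac3{14}(x-y)$.

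In either algorithm, a round lists the heaviest unlisted pair with probability at least $\frac12(9/17)^2>\frac18$. The expected number of rounds is therefore $O(|V|^2)$.

Fix an edge $uv\in E$ and a round. Condition on the earlier rounds, and suppose that they leave $u$ and $v$ unmatched, so that $uv$ is still unlisted. Condition also on the current sides and types of all other vertices. As a function of the sides and types of $u$ and $v$, define

$$Z=\frac{\mathbb E[\text{shares received by $u$ and $v$ in this round}]}{w_{uv}}-\Gamma\cdot\Pr[u\text{ or }v\text{ is matched in this round}],$$

where the only randomness is the cutoff, if there is one. We write $\mathbb E[Z]$ for the average over the sides and types of $u$ and $v$.

**Lemma 4.** *If $\mathbb E[Z]\ge0$ under every such conditioning, then the algorithm has ratio at least $\Gamma$.*

*Proof.* The final matching is maximal. So, with probability one, exactly one round begins with both $u$ and $v$ free and matches at least one of them. Averaging over the conditioning and summing over the rounds gives (1). ∎

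Let $B$ be the bipartite graph of crossing edges of $E$ whose endpoints are free at the start of the round. The round adds to the matching those edges of the greedy matching of $B$ that lie in the appended prefix.

The *solo edge* $e_u$ of $u$ is the edge that matches $u$ in the greedy run on $B-v$, if there is one. It depends on the side and type of $u$, but not on those of $v$ or on the cutoff. Let $P_u$ be the probability that $e_u$ is appended, and set

$$W_u=P_u\cdot\frac{\text{share of $u$ in }e_u}{w_{uv}},\qquad S_u=W_u-\Gamma P_u.$$

All three quantities are zero if $e_u$ does not exist. Define $e_v,P_v,W_v,S_v$ symmetrically. Let $P_{uv}$ be the probability that $uv$ is appended when it is crossing.

**Lemma 5.** *Consider the solo edges that exist, together with $uv$ if it is crossing.*

1. *If there are no such edges, then $Z=0$.*
2. *If $uv$ comes first, then $Z=(1-\Gamma)P_{uv}$.*
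3. *If $e_u$ comes first, then $Z\ge S_u$. If in addition $uv$ is crossing, then $Z\ge S_u+W_v$. The same holds with $u$ and $v$ exchanged.*

*Proof.* The greedy runs on $B$, $B-u$, and $B-v$ agree until one of them accepts an edge at $u$ or $v$. Hence the first edge under consideration is also the first edge of the greedy matching of $B$ that meets $\{u,v\}$, and if there is none, that matching misses both vertices. The round matches $u$ or $v$ exactly when this edge is appended. This proves everything except the term $W_v$.

If $uv$ is crossing and $e_v$ exists, then by Lemma 3 the run on $B$ matches $v$ no later than $e_v$. In both algorithms, an earlier edge at $v$ is at least as likely to be appended and gives $v$ at least as large a share. So $v$ contributes at least $W_v$. ∎

## 4 LP Formulation

In this section and the next two we consider WEIGHTED, with $\Gamma=11/20$. The bounds in Lemma 5 depend on both solo edges at once. We will bound them from below by a sum of two terms, one for each endpoint, and leave the choice of these terms to a linear program.

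### 4.1 Formulating the Variables

Only the sign of $\mathbb E[Z]$ matters, so we may multiply $Z$ and all the quantities $P,W,S$ by a common positive constant. We choose it so that an edge of priority $Aw_{uv}$ has $P=324000A^2$. If $u$ and $v$ have types $i$ and $j$, then $P_{uv}$ becomes

$$P_{ij}=\frac{324000}{(c_i+c_j)^2}.$$

A vertex of type $i$ whose solo edge has priority $Aw_{uv}$ has

$$W_i(A)=324000\,c_iA^3,\qquad S_i(A)=324000\,A^2(c_iA-\Gamma).$$

We take $A=0$ when there is no solo edge.

Raising the type of $v$ moves $uv$ later in the order. Thus, given the side and type of $u$, there is an *index* $k\in\{1,\dots,5\}$ such that $e_u$ precedes a crossing $uv$ exactly when $v$ has type $j\ge k$. The index is 5 if there is no solo edge. If $k\le4$, then $A\ge1/(c_i+c_k)$, so $W_u$ and $S_u$ are at least

$$W_{ik}=W_i\Big(\frac1{c_i+c_k}\Big)\qquad\text{and}\qquad S_{ik}=\min_{A\ge1/(c_i+c_k)}S_i(A).$$

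Our variables are two $4\times4$ tables $s_{ij}$ and $\ell_{ij}$ and two vectors $\eta_i$ and $m_i$. Put

$$a_{ii}=\frac{n_i}2,\qquad a_{ij}=n_j\ \ (j>i),\qquad b_i=\frac{n_i}2+\sum_{j<i}n_j.$$

Define

$$\Phi_i(k,W,S)=\sum_{j<k}n_j\big(s_{ij}+\min\{W,\ell_{ij}\}\big)+\sum_{j\ge k}n_jS+\sum_{j\ge i}a_{ij}\lambda_j+b_i\min\{0,S+\eta_i\}, \tag{3}$$

where $j$ ranges over the four types, $\lambda_j=S$ if $k\le4$, and $\lambda_j=\min\{S,-\eta_j\}$ if $k=5$.

### 4.2 Formulating the Constraints

**Theorem 6.** *Suppose that $s,\ell,\eta,m$ satisfy the following conditions for all types $i,j$.*

1. $s_{ij}=s_{ji}\ge-\Gamma P_{ij}$.
2. $s_{ij}+\ell_{ij}+\ell_{ji}\le(1-\Gamma)P_{ij}$.
3. $\Phi_i(k,W_{ik},S_{ik})\ge m_i$ *for* $k=1,\dots,4$.
4. $\Phi_i(5,W_i(A),S_i(A))\ge m_i$ *for all* $A\ge0$.
5. $2\sum_in_im_i\ge\sum_{i,j}n_in_js_{ij}$.

*Then WEIGHTED has ratio at least $\Gamma$.*

*Proof.* Let $u$ have type $i$ and index $k$, and let $v$ have type $j$. Let $(\hat W_u,\hat S_u)$ be $(W_{ik},S_{ik})$ if $k\le4$, and $(W_u,S_u)$ if $k=5$. In either case $\hat W_u\le W_u$ and $\hat S_u\le S_u$. Define

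$$\phi_u=\begin{cases}\hat S_u&\text{if } j\ge k,\\ s_{ij}+\min\{\hat W_u,\ell_{ij}\}&\text{if } j<k.\end{cases}$$

Make the symmetric definitions for $v$.

**Claim 1.** *If $u$ and $v$ are on opposite sides, then $Z\ge\phi_u+\phi_v-s_{ij}$.*

*Proof.* If $uv$ comes first, the right-hand side is at most $s_{ij}+\ell_{ij}+\ell_{ji}$, and we use condition 2. Otherwise we may assume that $e_u$ comes first. Then $\phi_u\le S_u$ and $Z\ge S_u+W_v$, so it suffices to show that $\phi_v-s_{ij}\le W_v$. This is immediate unless $e_v$ precedes $uv$. In that case $P_v\ge P_{ij}$, and condition 1 gives $\phi_v\le W_v-\Gamma P_{ij}\le W_v+s_{ij}$. ∎

If $u$ and $v$ are on the same side, call the vertex of smaller type the *leader* and the other the *follower*. A fair coin, used only in the analysis, breaks ties. Define

$$\psi_u=\begin{cases}\hat S_u&\text{if $u$ leads and }k\le4,\\ \min\{\hat S_u,-\eta_j\}&\text{if $u$ leads and }k=5,\\ \min\{0,\hat S_u+\eta_i\}&\text{if $u$ follows,}\end{cases}$$

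and define $\psi_v$ symmetrically.

**Claim 2.** *If $u$ and $v$ are on the same side, then $Z\ge\psi_u+\psi_v$.*

*Proof.* Say that $u$ leads, so that $\psi_u\le S_u$ and $\psi_v\le0$. If $e_u$ comes first, or if neither solo edge exists, then $Z\ge S_u$ and we are done.

Otherwise $e_v$ comes first and $Z\ge S_v$. If $k=5$, then $\psi_u+\psi_v\le-\eta_j+S_v+\eta_j=S_v$. If $k\le4$, write the priority of $e_v$ as $Aw_{uv}$. Since $e_v$ precedes $e_u$, we have $A\ge1/(c_i+c_k)$. Since $c_j\ge c_i$, it follows that

$$S_v=S_j(A)\ge S_i(A)\ge S_{ik}=\psi_u\ge\psi_u+\psi_v.\qquad∎$$

Now fix the side and type of $u$. This fixes $k$, $\hat W_u$, and $\hat S_u$. The vertex $v$ has each combination of a side and a type $j$ with probability $n_j/10$. So the expected contribution of $u$ to the bounds in the two claims is $\frac1{10}\Phi_i(k,\hat W_u,\hat S_u)$: the first two terms of (3) come from $\phi_u$, and the last two from $\psi_u$. By conditions 3 and 4, this is at least $m_i/10$. The same holds for $v$. Therefore

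$$\mathbb E[Z]\ge\frac1{50}\Big(2\sum_in_im_i-\sum_{i,j}n_in_js_{ij}\Big)\ge0,$$

and Lemma 4 completes the proof. ∎

Each $\Phi_i$ is a nonnegative combination of minima of affine functions of the variables. Conditions 1–5 are thus linear constraints.

## 5 Checking the Bound

Condition 4 has infinitely many constraints, because a solo edge can have any weight. We now replace it by three constraints for each type. Let

$$\sigma_i=324000\cdot\frac{4\Gamma^3}{27c_i^2}=\frac{7986}{c_i^2}.$$

**Lemma 7.** *Condition 4 holds if $\Phi_i(5,W,S)\ge m_i$ when $(W,S)$ is each of*

$$Q_1=\Big(0,-\frac{\sigma_i}4\Big),\qquad Q_2=\Big(\frac{7\sigma_i}{18},-\frac{23\sigma_i}{36}\Big),\qquad Q_3=\Big(\frac{10\sigma_i}9,-\sigma_i\Big).$$

*Proof.* By (2), for every $t>0$ we have

$$S_i(A)+(t-1)W_i(A)=324000\,(tc_iA^3-\Gamma A^2)\ge-\sigma_i/t^2.$$

Taking $t=2,\frac32,1$ shows that $(W_i(A),S_i(A))$ lies in the region

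$$W\ge0,\qquad S+W\ge-\frac{\sigma_i}4,\qquad S+\frac W2\ge-\frac{4\sigma_i}9,\qquad S\ge-\sigma_i.$$

This region is the convex hull of $Q_1,Q_2,Q_3$ plus the nonnegative quadrant. The function $\Phi_i(5,\cdot,\cdot)$ is concave and is nondecreasing in both arguments. Its minimum over the region is therefore attained at one of the three points. ∎

The values in condition 3 are also explicit. The function $S_i$ decreases to $-\sigma_i$ at $c_iA=2\Gamma/3=11/30$ and increases afterwards. We have $c_i/(c_i+c_k)>11/30$ except when $(i,k)=(1,4)$. Thus $S_{14}=-\sigma_1$, and $S_{ik}=S_i(1/(c_i+c_k))$ in all other cases.

## 6 Numerical Results

We prove Theorem 1 by giving a feasible solution. Take

$$s=\begin{pmatrix}-22&-63&-54&-69\\-63&113&62&1\\-54&62&47&127\\-69&1&127&126\end{pmatrix},\qquad
\ell=\begin{pmatrix}236&112&39&35\\315&94&2&0\\290&169&69&0\\249&184&24&0\end{pmatrix},$$

$$\eta=(81,57,33,11),\qquad m=(-475,0,269,298).$$

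*Condition 1.* The table $s$ is symmetric. Its entries are at least $-69$, while $\Gamma P_{ij}\ge\Gamma P_{44}>154$.

*Condition 2.* The following table compares the two sides. Its last row is rounded down.

| $ij$ | 11 | 12 | 13 | 14 | 22 | 23 | 24 | 33 | 34 | 44 |
|---|---|---|---|---|---|---|---|---|---|---|
| $s_{ij}+\ell_{ij}+\ell_{ji}$ | 450 | 364 | 275 | 215 | 301 | 233 | 185 | 185 | 151 | 126 |
| $(1-\Gamma)P_{ij}$ | 450 | 364.5 | 275.6 | 215.6 | 301.2 | 233.2 | 185.9 | 185.9 | 151.7 | 126.1 |

*Conditions 3 and 4.* By Lemma 7, there are seven points $(W,S)$ to check for each type. We list them with both coordinates rounded down, which can only decrease $\Phi_i$.

| | $i=1$ | $i=2$ | $i=3$ | $i=4$ |
|---|---|---|---|---|
| $k=1$ | (500, −50) | (445.5, 0) | (372.8, 35.9) | (313.3, 49.7) |
| $k=2$ | (364.5, −81) | (334.7, −33.5) | (290.3, 5.1) | (250.9, 23.6) |
| $k=3$ | (239.6, −97.2) | (228, −57.1) | (206.6, −20.7) | (184.8, −0.6) |
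| $k=4$ | (165.9, −98.6) | (162.3, −65) | (152.2, −33.2) | (140.1, −14.1) |
| $Q_1$ | (0, −24.7) | (0, −16.5) | (0, −10.2) | (0, −7) |
| $Q_2$ | (38.3, −63) | (25.6, −42.2) | (15.8, −26.1) | (10.7, −17.7) |
| $Q_3$ | (109.5, −98.6) | (73.3, −66) | (45.2, −40.8) | (30.7, −27.7) |

Substituting the rounded points into (3) gives the following exact values of $\Phi_i$.

| | $i=1$ | $i=2$ | $i=3$ | $i=4$ |
|---|---|---|---|---|
| $k=1$ | −475 | 0 | 269.25 | 298.2 |
| $k=2$ | −474.5 | 0.75 | 269.15 | 298 |
| $k=3$ | −474.1 | 0.7 | 269.75 | 298.4 |
| $k=4$ | −471.8 | 0.8 | 278.5 | 308.5 |
| $Q_1$ | −456.9 | 19.5 | 270.5 | 300 |
| $Q_2$ | −384.6 | 12.1 | 287.7 | 298.6 |
| $Q_3$ | −401.5 | 18.1 | 323.1 | 301.9 |

For example, the entry for $i=2$ and $k=3$ is

$$(-63+228)+(113+94)+3(-57.1)+3.5(-57.1)+1.5(-0.1)=0.7.$$

Every entry of column $i$ is at least $m_i$.

*Condition 5.* The sums $\sum_jn_js_{ij}$ are $-277$, $114$, $309$, and $311$. Hence $\sum_{i,j}n_in_js_{ij}=768$, whereas $2\sum_in_im_i=780$.

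Theorem 1 now follows from Theorem 6. ∎

## 7 Unit Weights

We turn to UNIT, with $\Gamma=4/7$. As in [HTWZ19], we reduce the bound to a function of a few thresholds.

We multiply $Z$ and all shares by 14. A vertex of rank $x$ whose solo partner has rank $a$ then has $W=7+3(x-a)$ and

$$S(x,a)=3(x-a)-1.$$

If $uv$ comes first, then $Z=6$. We ignore ties involving the ranks of $u$ and $v$, which have probability zero.

Fix a side for $u$. It has a solo edge exactly when, for some edge $uz$ of $B-v$, the vertex $z$ is still free in the run on $B-u-v$ at the position of $uz$. Lowering the rank of $u$ moves all these edges earlier. So there is a *threshold* such that $u$ has a solo edge at ranks below it and has none at ranks above it.

Let $p$ be the threshold of $u$ on the left, and $q$ that of $v$ on the right. Let $p'$ be the threshold of $v$ on the left, and $q'$ that of $u$ on the right. Define

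$$f(p,q)=6-8\sigma+\tfrac72\sigma^2-\sigma^3+pq(6\sigma-5),\qquad\text{where }\sigma=p+q,$$

$$h(p,p',q)=\tfrac89\Delta^3-\tfrac12\big(1+3(q-p')\big)\Delta^2,\qquad\text{where }\Delta=(p-p')^+.$$

**Lemma 8.** *We have $4\,\mathbb E[Z]\ge F$, where*

$$F=f(p,q)+f(p',q')+h(p,p',q)+h(p',p,q')+h(q,q',p)+h(q',q,p').$$

*Proof.* Let $x,y$ be the ranks of $u,v$. Let $a,b$ be the ranks of their solo partners, when these exist.

First suppose that $u$ is on the left and $v$ on the right. Then $e_u$ precedes $uv$ exactly when $a<y$, and $e_v$ does so exactly when $b<x$. Lemma 5 gives the following.

- If $x>p$ and $y>q$, then $Z=6$.
- If $x<p$ and $y>q$, then $Z=6$ for $y<a$, and $Z\ge S(x,a)$ for $y>a$. The case $x>p$, $y<q$ is symmetric.
- If $x<p$ and $y<q$, then
$$Z\ge6-3(1-x)\mathbf 1[a<y]-3(1-y)\mathbf 1[b<x].$$
Indeed, $Z=6$ if both indicators vanish. Otherwise $Z\ge6+3(y-a)+3(x-b)$. This is at least $6-3(1-x)$ when $a<y$, and at least $6-3(1-y)$ when $b<x$.

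Next suppose that both vertices are on the same side. Among those that have a solo edge, take the one of smaller rank. Then $Z$ is at least its value of $S$. To see this, say that it is $u$. If $e_u$ comes first, we use Lemma 5. If $e_v$ comes first, then $x<y$ and $y+b\le x+a$, so $Z\ge S(y,b)\ge S(x,a)$.

Add these bounds over the four choices of sides and integrate over the ranks. The result is

$$6\big[pq+(1-p)(1-q)\big]+6\big[p'q'+(1-p')(1-q')\big]$$

plus four integrals, one for each vertex on each side. The integral for $u$ on the left is $\int_0^p\Psi_x(a(x))\,dx$, where

$$\Psi_x(a)=-3(1-x)(q-a)^++6(a-q)^++\big(2-\max\{a,q\}-\min\{x,p'\}\big)S(x,a).$$

In the last coefficient, $1-\max\{a,q\}$ comes from placing $v$ on the right, and $1-\min\{x,p'\}$ from placing it on the left.

We claim that $\Psi_x(a)\ge\Psi_x(q)-d^2/3$, where $d=(x-p')^+$. For $a<q$,

$$\Psi_x'(a)=-3(1-q)-3d\le0.$$

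For $a>q$, using $d\le1$,

$$\Psi_x'(a)=1+6a-3d\ge6(a-q)-2d.$$

In the second case $\Psi_x(a)-\Psi_x(q)\ge3(a-q)^2-2d(a-q)\ge-d^2/3$, which proves the claim.

Since $\Psi_x(q)=(2-q-x+d)S(x,q)$, the integral for $u$ on the left is at least

$$\int_0^p(2-q-x)S(x,q)\,dx+\int_0^p\Big(d\cdot S(x,q)-\frac{d^2}3\Big)dx.$$

The first integral equals $-2p+\frac72p^2-p^3-5pq+3pq^2$, and the second equals $h(p,p',q)$. Adding the three symmetric bounds and the two bracketed terms gives $F$. ∎

Lemma 10 in Appendix A shows that $F\ge0$ on $[0,1]^4$. Together with Lemmas 4 and 8, this proves Theorem 2. ∎

## 8 Limits of our Method

We establish (1) for every edge, so both theorems hold even against the maximum fractional matching. This also means that no argument of this kind can exceed $2/3$, as one sees by summing (1) over a triangle with unit weights.

For the parameters of WEIGHTED, a better solution of the linear program would gain very little.

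**Proposition 9.** *For $\Gamma\ge0.554$, there are priorities for the solo edges under which the lower bounds of Lemma 5 for WEIGHTED have negative average.*

*Proof.* For both vertices and both sides, give type $i\le3$ a solo edge with $A=1/(c_i+c_{i+1})$ that wins ties against $uv$. Give type 4 no solo edge. Write $R_i=W_{i,i+1}-\Gamma P_{i,i+1}$.

If $uv$ is crossing and the types are equal, then $uv$ comes first. In every other case a solo edge of the smaller type comes first, if one exists. Counting the cases, 50 times the average is

$$(1-\Gamma)(P_{11}+P_{22}+P_{33}+4P_{44})+17R_1+13R_2+9R_3+2W_{23}+4W_{34}.$$

This is less than $14802-26747\,\Gamma$, which is negative for $\Gamma\ge0.554$. ∎

This limits what Lemma 5 alone can prove. It is not an upper bound on the true ratio of the algorithm.

## 9 Conclusion

The best possible ratio for oblivious matching in general graphs remains unknown, with or without weights. We used four types so that the solution in Section 6 could be checked by hand. A finer grid may give a larger ratio, and it would be interesting to know whether edge weights also admit $4/7$.

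When $u$ and $v$ are on the same side, our analysis counts the share of only one of them. The compensation arguments of [TWZ23, DY26] recover part of the share of a vertex that is hurt in this way, and they might combine with random bipartitions. A natural next target is $1-\frac1e$, which to our knowledge is open even for unit weights.

## Appendix A: Bounding the Function of the Thresholds

Here we prove the inequality used at the end of Section 7.

**Lemma 10.** *The function $F$ of Lemma 8 is nonnegative on $[0,1]^4$.*

*Proof.* We begin with a bound on $f$.

**Claim.** $f(p,q)\ge\frac18+\frac72\big(p+q-\frac54\big)^2$.

*Proof.* With $\sigma=p+q$, the difference between the two sides is

$$\tfrac{13}{32}+\tfrac34\sigma-\sigma^3+pq(6\sigma-5).$$

- If $\sigma\le\frac56$, we use $pq\le\sigma^2/4$. The difference is at least $\frac{13}{32}+\frac14\sigma(1-\sigma)(3-2\sigma)>0$.
- If $\frac56\le\sigma\le1$, we use $pq\ge0$. The difference is at least $\frac{13}{32}-\frac14>0$.
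- If $\sigma=1+\gamma$ with $0\le\gamma\le1$, we use $pq\ge\gamma$. The difference is at least $\frac5{32}-\frac54\gamma+3\gamma^2-\gamma^3$. For $\gamma\le\frac12$ this is at least $\frac52(\gamma-\frac14)^2$. For $\gamma\ge\frac12$ it is positive because $3\gamma-\gamma^2\ge\frac54$. ∎

Let $d=|p+q-p'-q'|$. The claim implies that

$$f(p,q)+f(p',q')\ge\tfrac14+\tfrac74d^2.$$

Exchanging the primed and unprimed variables leaves $F$ unchanged, so we may assume that $p\ge p'$. Let $\Delta=p-p'$ and $t=|q-q'|$.

*Case 1: $q\ge q'$.* Then $d=\Delta+t$. Two of the $h$ terms vanish, and the others are at least $\frac89\Delta^3-2\Delta^2$ and $\frac89t^3-2t^2$. By (2),

$$F\ge\tfrac14+\big(\tfrac89\Delta^3-\tfrac14\Delta^2\big)+\big(\tfrac89t^3-\tfrac14t^2\big)\ge\tfrac14-\tfrac6{1024}>0.$$

*Case 2: $q\le q'$.* The substitution $(p,q,p',q')\mapsto(q',p',q,p)$ preserves $F$, preserves this case, and exchanges $\Delta$ with $t$. So we may assume that $\Delta=t+d$. The $h$ terms sum to

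$$\tfrac89(\Delta^3+t^3)-\tfrac12(\Delta^2+t^2)-\tfrac32(q-p')(\Delta^2-t^2).$$

Using $q-p'\le q\le1-t$ and expanding, we get

$$F\ge\tfrac14+\big(\tfrac{16}9t^3-t^2\big)+td\big(\tfrac{17}3t+\tfrac{25}6d-4\big)+\big(\tfrac89d^3-\tfrac14d^2\big).$$

By (2), the second term is at least $-\frac3{64}$ and the fourth is at least $-\frac3{1024}$.

For the third term, let $z=5t+4d$. The term is at least $td(z-4)$, and $td\le z^2/80$. So it is either nonnegative or at least $(z^3-4z^2)/80\ge-\frac{16}{135}$, again by (2). Hence

$$F\ge\tfrac14-\tfrac3{64}-\tfrac{16}{135}-\tfrac3{1024}>0.\qquad∎$$
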